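\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\sumast}{\sideset{}{^*}\sum}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[A secondary term in the fourth moment]{Gauss sums, Kuznetsov formula and a secondary term in the fourth moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate the fourth moment of Dirichlet $L$-functions at the central point, smoothly averaged over conductors $q\asymp Q$, with error $O(Q^{39/32+\varepsilon})$. The formula contains a negative secondary term of order $Q^{3/2}(\log Q)^3$. The same spectral identity treats products of two twisted modular $L$-functions, and gives a power saving for the normalized central values of the twists of a level one cusp form on $\GL(4)$.
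\end{abstract}

\subjclass[2020]{11M06, 11F66, 11F72, 11L05}
\keywords{Dirichlet $L$-function, fourth moment, secondary term, Gauss sum, Kloosterman sum, Kuznetsov formula, spectral identity}

\maketitle

\section{Introduction}

\subsection{Gauss sums and modular forms}

Let $\chi\pmod q$ be a primitive character, let $e(x):=e^{2\pi i x}$, and write
\[
\epsilon_\chi:=\frac1{\sqrt q}\sum_{x\,(q)}\chi(x)e\Big(\frac xq\Big),\qquad
S(m,n;c):=\sumast_{x\,(c)}e\Big(\frac{mx+n\overline x}{c}\Big).
\]
Up to sign, $\epsilon_\chi^2$ is the root number of the twist by $\chi$ of a modular form of level $1$. Kwan and Leung \cite{KL} showed how it emerges from the Kloosterman sums in the Petersson formula, and so obtained the twisted functional equation from the trace formula. Deng and Wu \cite{DW} have since treated the symmetric square in a similar spirit.

We use the link between $\epsilon_\chi^2$ and the trace formula in the opposite direction, to learn about central values. A twisted $L$-function of degree four has root number $\epsilon_\chi^4$, up to a constant. Multiplying its central value by $\overline{\epsilon_\chi}^{\,2}$ leaves a squared Gauss sum in each half of the approximate functional equation. The following elementary identity then converts a sum over all conductors into sums of Kloosterman sums for congruence groups.

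\begin{prop}\label{charsum}
For $q\ge1$ and $n\in\Z$, we have
\begin{equation}\label{charid}
K(n;q):=\sumast_{\chi\,(q)}\overline{\epsilon_\chi}^{\,2}\chi(n)
=\sum_{\substack{abc=q,\ a\mid n\\ (ab,c)=1}}\mu^2(ab)\,\frac{\mu(b)}{b}\,\frac{\varphi(c)}{c}\,
S\Big(\frac na\,\overline{ab^2},1;c\Big),
\end{equation}
where the star restricts the sum to primitive characters.
\end{prop}

\subsection{Global results}

The basic example is $|L(\frac12,\chi)|^4=\chi(-1)\overline{\epsilon_\chi}^{\,2}L(\frac12,\chi)^4$. Its average over $\chi\pmod q$ was studied by Heath-Brown \cite{HB4} and Soundararajan \cite{So}. For prime $q$, Young \cite{Y1} established the full main term predicted by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, saving $q^{5/512-\varepsilon}$. The exponent was raised to $1/32$ in \cite{BFKMM}, and Wu \cite{Wu} obtained a power saving for general $q$. For the analogous second moment of twisted modular $L$-functions, see \cite{BM,BP}. All of these savings are far smaller than $q^{1/2}$. After averaging over $q\asymp Q$, Hoffstein and Lee \cite{HLe} saved $Q^{1/2-\theta-\varepsilon}$ for two holomorphic cusp forms of equal weight, with imprimitive characters included.

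Here and below, $\theta\le 7/64$ is an admissible exponent towards the Ramanujan conjecture for $\GL(2)$ over $\mathbb Q$, at all places including the infinite one \cite[App.~2]{Kim}. There are about $Q^2$ primitive characters of conductor $q\asymp Q$, so square-root cancellation would mean an error of size $Q^{1+\varepsilon}$. We reach this up to a factor $Q^{2\theta}$, and find that a second main term lies in between. Fix a non-negative $W\in C_c^\infty(0,\infty)$ and let $\widetilde W(w):=\int_0^\infty W(x)x^{w-1}dx$.

\begin{thm}\label{fourth}
There are polynomials $P_4$ and $P_3$ of degrees at most $4$ and $3$, depending only on $W$, such that
\begin{equation}\label{fourtheq}
\sum_q W\Big(\frac qQ\Big)\sumast_{\chi\,(q)}|L(\tfrac12,\chi)|^4
=Q^2P_4(\log Q)+Q^{3/2}P_3(\log Q)+O(Q^{1+2\theta+\varepsilon}).
\end{equation}
The cubic coefficient of $P_3$ is $\frac13\,\mathfrak C\,\widetilde W(3/2)$, where, with $x=p^{-1/2}$,
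\begin{equation}\label{const}
\mathfrak C:=\zeta(\tfrac12)^3\prod_p(1-x)^3\Big(1+3x+5x^2+3x^3+x^4+(x^2-x^4-x^6)(1-x^2)^3\Big)<0 .
\end{equation}
A formula of the shape \eqref{fourtheq} holds for each parity separately, and the whole term $Q^{3/2}P_3(\log Q)$ comes from the even characters.
\end{thm}

The main terms of \cite{CFKRS} do not account for $P_3$. Consequently the error $O(q^{1/2+\varepsilon})$ expected for a single modulus would be best possible.

\begin{cor}\label{omega}
Let $E(q)$ be the difference between $\sum^*_{\chi\,(q)}|L(\frac12,\chi)|^4$ and its main term in \cite{CFKRS,Y1,Wu}. Then
\[
\liminf_{q\to\infty}\frac{E(q)}{q^{1/2}(\log q)^3}\le\frac{\mathfrak C}3<0 .
\]
\end{cor}

The term $P_3$ is the counterpart of the term $2\zeta(\frac12)^2\sqrt q$ that Heath-Brown \cite{HB2} found in the second moment. One may also compare the secondary term in the cubic moment of quadratic $L$-functions, established by Diaconu and Whitehead \cite{DiW}. For cusp forms there is no such term.

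\begin{thm}\label{modular}
Let $f_1,f_2$ be normalized Hecke cusp forms of level $1$, each holomorphic or Maass. There is a polynomial $P_1$ of degree at most $1$, constant if $f_1\ne f_2$, such that
\[
\sum_q W\Big(\frac qQ\Big)\sumast_{\chi\,(q)}L(\tfrac12,f_1\times\chi)\overline{L(\tfrac12,f_2\times\chi)}
=Q^2P_1(\log Q)+O(Q^{1+2\theta+\varepsilon}).
\]
\end{thm}

No shifted convolution problem occurs in our argument, so it also applies when the $L$-function does not factor. For a cusp form on $\GL(4)$, Radziwi\l\l\ and Yang \cite{RY} proved the non-vanishing of twisted central values by saving a power of $\log Q$ in a first moment over special moduli. Let $\Pi$ be a unitary cuspidal representation of $\GL_4(\mathbb A_{\mathbb Q})$ with trivial central character, unramified at every prime. There are constants $\eta_0,\eta_1$ of modulus $1$ (see Sect.~\ref{degfour}) such that
\begin{equation}\label{Zdef}
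Z(\chi):=\eta_\kappa\,\overline{\epsilon_\chi}^{\,2}L(\tfrac12,\Pi\times\chi)
\end{equation}
is real for every primitive $\chi$ with $\chi(-1)=(-1)^\kappa$. This is the analogue of Hardy's function.

\begin{thm}\label{glfour}
For such $\Pi$ and $\kappa\in\{0,1\}$, we have
\begin{equation}\label{Mdef}
\mathcal M_\kappa(Q):=\sum_q W\Big(\frac qQ\Big)\sumast_{\substack{\chi\,(q)\\ \chi(-1)=(-1)^\kappa}}Z(\chi)\ \ll\ Q^{3/2+\varepsilon}.
\end{equation}
\end{thm}

\begin{cor}\label{signs}
For large $Q$, each of the inequalities $Z(\chi)>0$ and $Z(\chi)<0$ holds for $\gg Q^{2-\varepsilon}$ primitive characters of any given parity with conductor in $[Q/20,20Q]$.
\end{cor}

\begin{remark}
Splitting the root number evenly in degree four is the idea behind the balanced Voronoi formula of Miller and Zhou \cite{MZ}. Blomer, Li and Miller \cite{BLM} combined that formula with the Kuznetsov formula to prove a reciprocity law for $\GL(4)\times\GL(2)$. We apply the same splitting to the family of Dirichlet twists itself. The resulting identity (Prop.~\ref{specid}) plays the role that Motohashi's formula \cite{Mot} plays for the fourth moment of $\zeta$.
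\end{remark}

\begin{remark}
The average over $q$ is essential: we prove no new upper bound for an individual $E(q)$. The method is also tied to degree four, since in degree five one half of the approximate functional equation would contain hyper-Kloosterman sums. Unlike \cite{KL}, we take the known functional equations as input.
\end{remark}

\subsection{A road map for Theorems \ref{fourth}, \ref{modular} and \ref{glfour}}

\subsubsection{From characters to the spectrum}
Apart from the sieve in \eqref{charid}, the moment is
\[
\sum_n\frac{A(n)}{\sqrt n}\sum_q W\Big(\frac qQ\Big)V\Big(\frac n{q^2}\Big)S(\pm n,1;q),
\]
where $A(n)$ are the coefficients of a degree four $L$-function $L(s,\Pi)$ and $V$ is a cutoff. Since $\sqrt n/q$ is essentially bounded, so are the spectral parameters in the Kuznetsov formula. For each $\pi$ in the spectrum, the $n$-sum becomes a Mellin integral of $Q^{2s}L(s,\Pi\times\pi)$; see Sect.~\ref{stage}.

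\subsubsection{The cost of primitivity}
The sieve brings in the levels $N=ab^2r$, where $r\mid c$. The sum over these levels costs only $Q^\varepsilon$ on any line $\re s=\sigma$ where $L(s,\Pi\times\pi)$ is $O(N^\varepsilon)$ on average. The large sieve provides this for $\sigma>1/2+\theta$ if $\Pi$ splits into two factors of degree two, and for $\sigma=3/4$ in general; see Sect.~\ref{nonpolar}.

\subsubsection{Two colliding poles}
In Thm.~\ref{fourth}, the Eisenstein series with parameter $z$ contributes $\zeta(s+z)^4\zeta(s-z)^4$. Because $V(0)=1$, the Bessel transform has a pole at $s=1/2+z$. This meets the pole $s=1-z$ at $(s,z)=(3/4,1/4)$, and the collision produces $Q^{3/2}$. We compute the Euler product in Sect.~\ref{local} and the residue in Sect.~\ref{polar}.

\section{Preliminaries}

Throughout, $Q$ is large, $\sigma=\re s$, and $B$ is a large constant which may change from line to line. Implied constants may depend on $\Pi$, $W$, $\varepsilon$ and the lines of integration.

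\subsection{$L$-functions of degree four}\label{degfour}
We treat three cases together:
\[
\text{(E)}\ \ \Pi=1\boxplus1\boxplus1\boxplus1,\qquad
\text{(M)}\ \ \Pi=f_1\boxplus f_2,\qquad
\text{(C)}\ \ \Pi\text{ as in Thm.~\ref{glfour}}.
\]
Put $\sigma_1:=1/2+\theta+\varepsilon$ in cases (E) and (M), and $\sigma_1:=3/4$ in case (C). Write $L(s,\Pi)=\sum A(n)n^{-s}=\prod_p\mathcal P_p(p^{-s})^{-1}$, where
\[
\mathcal P_p(X)=\prod_{i=1}^4(1-\alpha_i(p)X)=1-e_1(p)X+e_2(p)X^2-e_3(p)X^3+X^4 .
\]
Let $\alpha^*$ be the completely multiplicative function with $\alpha^*(p)=\max_i|\alpha_i(p)|$. Then $\alpha^*(p)<p^{1/2}$ by \cite{JS}, and $\alpha^*(p)\le p^\theta$ in cases (E) and (M). We also have
\begin{equation}\label{ejbound}
\sum_p\frac{|e_j(p)|}{p^{1+\varepsilon}}<\infty\quad(j=1,2,3),\qquad
\sum_a\frac{\mu^2(a)\alpha^*(a)}{a^{1+\varepsilon}}<\infty .
\end{equation}
The first bound follows from Rankin--Selberg theory, applied in case (C) with $j=2$ to Kim's exterior square lift \cite[Thm.~A]{Kim}. The second follows from the first, as $\alpha^*(p)\le 2+\sum_j|e_j(p)|$.

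Let $\chi$ be primitive modulo $q>1$ with $\chi(-1)=(-1)^\kappa$, and let $\gamma_\kappa(s):=L(s,\Pi_\infty\otimes\operatorname{sgn}^\kappa)$. This factor is holomorphic for $\sigma\ge1/2$. The function $\Lambda(s):=q^{2s}\gamma_\kappa(s)L(s,\Pi\times\chi)$ is entire, and
\[
\Lambda(s)=w_\kappa\,\epsilon_\chi^4\,\overline{\Lambda(1-\overline s)},\qquad |w_\kappa|=1,
\]
where $w_\kappa$ depends only on $\Pi$ and $\kappa$. Choose $\eta_\kappa$ with $\eta_\kappa^2=\overline{w_\kappa}\,\gamma_\kappa(\frac12)/\overline{\gamma_\kappa(\frac12)}$, and define $Z(\chi)$ and $\mathcal M_\kappa(Q)$ by \eqref{Zdef} and \eqref{Mdef} in all three cases. Then $Z(\chi)$ is real. In case (E), the choice $\eta_\kappa=(-1)^\kappa$ gives $Z(\chi)=|L(\frac12,\chi)|^4$. In case (M), the functional equation for $f_2\times\chi$ shows that the summand in Thm.~\ref{modular} is $Z(\chi)$ times a constant depending only on $f_1,f_2,\kappa$.

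Fix $\kappa$ and set
\[
V(y):=\int_{(1)}\frac{\gamma_\kappa(\frac12+u)}{\gamma_\kappa(\frac12)}\,e^{u^2}y^{-u}\,\frac{du}{2\pi i\,u}.
\]
Shifting the contour gives $(y\partial_y)^jV(y)\ll_{j,B}(1+y)^{-B}$. In case (E) it also gives
\begin{equation}\label{Vsmall}
(y\partial_y)^j\big(V(y)-1\big)\ll_j y^{1/2-\varepsilon}.
\end{equation}

\subsection{Bessel transforms}
For $|\re z|<1/2$ and $x>0$, define the kernels
\begin{align*}
k_z^+(x)&:=\frac{\pi\,(J_{-2z}(x)-J_{2z}(x))}{2\sin\pi z}=2\int_0^\infty\cos(x\cosh v)\cosh(2zv)\,dv,\\
k_z^-(x)&:=\frac{\pi\,(I_{-2z}(x)-I_{2z}(x))}{2\sin\pi z}=2\int_0^\infty\cos(x\sinh v)\cosh(2zv)\,dv,
\end{align*}
and put $\widehat\phi^{\,\pm}(z):=\int_0^\infty k_z^\pm(x)\phi(x)\,dx/x$. This is even in $z$. Our test functions are
\[
\Phi_s(4\pi y):=y^{2s-1}V(y^2).
\]

\begin{lemma}\label{bessel}
The following hold locally uniformly in $\re s$ and $\re z$.
\begin{enumerate}
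\item[(a)] If $\sigma>1/2+|\re z|$, then $\widehat\Phi_s^\pm(z)\ll_j|s|^{2j}(1+|z|)^{1-2j}$ for all $j\ge0$. If $\sigma>1/2$ and $k\ge2$, then $\int_0^\infty J_{k-1}(x)\Phi_s(x)\,dx/x\ll_j|s|^{2j}k^{-2j}$.
\item[(b)] In case \textup{(E)}, the function $((s-\frac12)^2-z^2)\widehat\Phi_s^\pm(z)$ extends holomorphically, with polynomial growth, to $|\re z|<\min(1/2,\sigma)$. For $0<\re z<1/2$ and either sign,
\begin{equation}\label{archres}
\Res_{s=1/2+z}\widehat\Phi_s^\pm(z)=\frac{\pi(2\pi)^{-2z}}{4\sin(\pi z)\Gamma(1-2z)} .
\end{equation}
At $z=1/4$ this equals $1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split the $v$-integrals at $1+\log(1+1/x)$, and integrate by parts once in the tail. This gives
\begin{equation}\label{kernelbd}
k_z^\pm(x)\ll(1+|z|)\big(1+x^{-2|\re z|-\varepsilon}\big).
\end{equation}
The operator $\mathcal D^\pm:=(x\partial_x)^2\pm x^2$ is formally self-adjoint for $dx/x$. It satisfies $\mathcal D^\pm k_z^\pm=4z^2k_z^\pm$ and $\mathcal D^+J_{k-1}=(k-1)^2J_{k-1}$. Since $(\mathcal D^\pm)^j\Phi_s(x)\ll|s|^{2j}x^{2\sigma-1}(1+x)^{-B}$ and $|J_{k-1}|\le1$, part (a) follows by partial integration.

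For (b), let $\Psi_s:=(\mathcal D^\pm-(2s-1)^2)\Phi_s$, so that $\widehat\Psi_s^\pm(z)=(4z^2-(2s-1)^2)\widehat\Phi_s^\pm(z)$ in the range of (a). By \eqref{Vsmall} we have $\Psi_s(x)\ll(1+|s|)x^{2\sigma-\varepsilon}(1+x)^{-B}$. Together with \eqref{kernelbd}, this gives the continuation. The pole at $s=1/2+z$ comes from the leading term
\[
\frac{\pi}{2\sin\pi z}\,\frac{(2\pi y)^{-2z}}{\Gamma(1-2z)}
\]
of $k_z^\pm(4\pi y)$ as $y\to0$. As $\int_0^1y^{2s-1-2z}\,dy/y=\frac12(s-\frac12-z)^{-1}$, we obtain \eqref{archres}.
\end{proof}

\subsection{The Kuznetsov formula}
The spectrum of $\Gamma_0(N)$ is made up of newforms $\pi$ of conductor $N_\pi\mid N$ and their oldforms. The newforms are of three kinds:
\begin{itemize}
\item Maass forms of parameter $t_\pi$, for which $\widehat\phi^{\,\pm}(\pi):=\widehat\phi^{\,\pm}(it_\pi)$;
\item holomorphic forms of weight $k=:t_\pi$, for which $\widehat\phi^{\,+}(\pi):=\int J_{k-1}(x)\phi(x)\,dx/x$ and $\widehat\phi^{\,-}(\pi):=0$;
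\item Eisenstein series $\psi|\cdot|^{it}\boxplus\overline\psi|\cdot|^{-it}$ with $\psi$ primitive modulo $h$, for which $N_\pi=h^2$, $t_\pi=t\in\R$ and $\widehat\phi^{\,\pm}(\pi):=\widehat\phi^{\,\pm}(it)$.
\end{itemize}
We write $\int_{N_\pi\mid N}d\pi$ for the sum over the first two kinds plus $\sum_\psi\int_\R dt$. The Hecke eigenvalues $\lambda_\pi$ are taken to vanish at non-integers. Let $\nu(N):=N\prod_{p\mid N}(1+1/p)$.

\begin{lemma}\label{kuz}
Let $abr$ be squarefree, $M=ab^2$ and $N=Mr$. For $m\ge1$ and $\phi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{kuzeq}
\sum_{\substack{r\mid c\\(c,M)=1}}\frac{S(\pm m\overline M,1;c)}{c\sqrt M}\,\phi\Big(\frac{4\pi\sqrt m}{c\sqrt M}\Big)
=\int_{N_\pi\mid N}\omega^\pm_{\pi,N}\,\varrho_\pi(m)\,\widehat\phi^{\,\pm}(\pi)\,d\pi ,
\end{equation}
where $\omega^\pm_{\pi,N}\ll N^{-1+\varepsilon}(1+|t_\pi|)^2$ and
\begin{equation}\label{rho}
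\varrho_\pi(m)=\sum_{d\mid N/N_\pi}c_\pi(d)\sqrt d\,\lambda_\pi(m/d),\qquad c_\pi(d)\ll N^\varepsilon .
\end{equation}
Suppose that $N_\pi=1$. Then $\omega^\pm_{\pi,N}=\omega^\pm_{\pi,1}/\nu(N)$, and $\omega^\pm_{\pi,1}=\frac1\pi|\zeta(1+2it)|^{-2}$ for the Eisenstein series. Moreover $\varrho_\pi(m)/\nu(N)$ is a product of local factors. With $p^i\,\|\,m$, $\lambda_i:=\lambda_\pi(p^i)$, $\lambda:=\lambda_1$ and $\Delta:=(p+1)^2-p\lambda^2$, the factor at $p$ is
\begin{equation}\label{localrho}
\begin{cases}
\lambda_i,&p\nmid N,\\
\big((p+1)\lambda_i-p\lambda\lambda_{i-1}\big)/\Delta,&p\mid r,\\
\sqrt p\,\big((p+1)\lambda_{i-1}-\lambda\lambda_i\big)/\Delta,&p\mid a,\\
\big(p^2\lambda_{i-2}-p\lambda\lambda_{i-1}+\lambda_i\big)/\big((p-1)\Delta\big),&p\mid b.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Sect.~2.3]{KY}, the left side of \eqref{kuzeq} is the sum of Kloosterman sums for the cusps $\infty$ and $1/r$ of $\Gamma_0(N)$, with the Atkin--Lehner involution $w_M$ as the scaling matrix at $1/r$. The Kuznetsov formula \cite[Thm.~1]{DI} expands it over an orthonormal basis of forms $F$, in terms of the $(\pm m)$-th coefficient of $F$ and the first coefficient of $F|w_M$. Our normalization for $N=1$ is that of \cite[Chp.~2]{Mot}.

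Group the basis by newforms $f\in\pi$, and let $f_d$ be the oldform with coefficients $\sqrt d\,\lambda_\pi(m/d)$. The Gram matrix $G:=(\langle f_d,f_{d'}\rangle/\langle f,f\rangle)_{d,d'\mid N/N_\pi}$ is a tensor product over primes; see \cite[Sect.~5]{BM} for cusp forms and \cite[Sect.~8]{Y2} for Eisenstein series. At $p\mid N_\pi$, the local matrix has size at most $2$ and off-diagonal entries $\pm1/p$. At $p\nmid N_\pi$, it is an upper left block of
\[
\begin{pmatrix}1&\xi&\xi'\\ \xi&1&\xi\\ \xi'&\xi&1\end{pmatrix},\qquad
\xi=\frac{\lambda\sqrt p}{p+1},\qquad \xi'=\frac{\lambda\xi}{\sqrt p}-\frac1p .
\]
This $3\times3$ matrix sends $(p^{-1},-\lambda p^{-1/2},1)^T$ to $(0,0,(1-\xi^2)(1-p^{-2}))^T$, and its determinant is $(1-\xi^2)^2(1-p^{-2})$. As $\theta<1/2$, the number $1-\xi^2=\Delta/(p+1)^2$ is bounded away from $0$. Hence $G$ and $G^{-1}$ have norms $O(N^\varepsilon)$.

Let $u_d$ be the first coefficient of $f_d|w_M$. The class of $\pi$ then contributes as stated, with $(c_\pi(d))_d=G^{-1}\overline u$ and with $\omega^\pm_{\pi,N}$ equal to $\langle f,f\rangle^{-1}$ times an archimedean normalizing factor. The bound for $\omega^\pm_{\pi,N}$ follows from \cite{HLo} and the standard lower bound for $L(1+2it,\psi^2)$. Since $w_M$ acts unitarily on the class, $u^TG^{-1}\overline u=(G^{-1})_{1,1}$, and so $c_\pi(d)\ll N^\varepsilon$.

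If $N_\pi=1$, then $\langle f,f\rangle$ is proportional to the index $\nu(N)$. Also $w_M$ permutes the $f_d$ and takes $f_M$ to $f_1$. Thus $c_\pi$ is the column of $G^{-1}$ indexed by $M$. Its local components are
\[
\frac{(1,-\xi)}{1-\xi^2},\qquad\frac{(-\xi,1)}{1-\xi^2},\qquad\frac{(p^{-1},-\lambda p^{-1/2},1)}{(1-\xi^2)(1-p^{-2})}
\]
for $p\mid r$, $p\mid a$ and $p\mid b$ respectively. This gives \eqref{localrho}.
\end{proof}

\subsection{Mean values}
The following consequences of the large sieve are proved in App.~\ref{app}.

\begin{lemma}\label{mean}
For $\re s=\sigma_1$ and $\ell,T\ge1$, we have
\begin{equation}\label{meancusp}
\sum_{\substack{\pi\ \mathrm{cuspidal}\\ N_\pi=\ell,\ |t_\pi|\le T}}|L(s,\Pi\times\pi)|\ll\ell^{1+\varepsilon}(T+|s|)^B .
\end{equation}
For $1/2\le\re s<1$ and $D\ge1$, we have
\begin{equation}\label{meanchar}
\sum_{1<q\le D}\ \sumast_{\chi\,(q)}|L(s,\Pi\times\chi)|^2\ll D^{2+\varepsilon}(1+|s|)^B .
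\end{equation}
\end{lemma}

\section{The spectral identity: Gauss--Kloosterman--Kuznetsov}\label{stage}

\subsection{Step 1: Approximate functional equation}
For primitive $\chi$ of conductor $q>1$ and parity $\kappa$, \cite[Thm.~5.3]{IK} gives
\[
Z(\chi)=2\re\Big(\eta_\kappa\,\overline{\epsilon_\chi}^{\,2}\sum_n\frac{A(n)\chi(n)}{\sqrt n}V\Big(\frac n{q^2}\Big)\Big).
\]
Detecting the parity by $\frac12(1+(-1)^\kappa\chi(-1))$, we get
\begin{equation}\label{MB}
\mathcal M_\kappa(Q)=\re\Big(\eta_\kappa\big(\mathcal B^++(-1)^\kappa\mathcal B^-\big)\Big),\qquad
\mathcal B^\pm:=\sum_{q,n}W\Big(\frac qQ\Big)\frac{A(n)}{\sqrt n}V\Big(\frac n{q^2}\Big)K(\pm n;q).
\end{equation}

\subsection{Step 2: The character sum}

\begin{proof}[Proof of Prop.~\ref{charsum}]
For $(q_1,q_2)=1$, the factorization of Gauss sums gives
\[
K(n;q_1q_2)=K(n\overline{q_2}^{\,2};q_1)\,K(n\overline{q_1}^{\,2};q_2),
\]
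and $S(n,1;q)$ obeys the same rule. It therefore suffices to show that, for $j\ge1$,
\begin{equation}\label{Kp}
K(n;p^j)=\Big(1-\frac1p\Big)S(n,1;p^j)+\mathbf 1_{j=1}\Big(\mathbf 1_{p\mid n}-\frac1p\Big).
\end{equation}
Indeed, multiplying out \eqref{Kp} produces the sums $S(n\,\overline{ab}^{\,2},1;c)$ with $a\mid n$, as in \eqref{charid}.

If $p\mid n$, then $K(n;p^j)=0$ and $S(n,1;p^j)=-\mathbf 1_{j=1}$, so \eqref{Kp} holds. If $p\nmid n$, orthogonality gives
\[
\sum_{\chi\,(p^j)}\Big(\sum_{x\,(p^j)}\overline\chi(x)e(x/p^j)\Big)^2\chi(n)=\varphi(p^j)S(n,1;p^j).
\]
The primitive characters contribute $p^jK(n;p^j)$. The others contribute $0$ if $j\ge2$ and $1$ if $j=1$. This proves \eqref{Kp}.
\end{proof}

Insert \eqref{charid} into $\mathcal B^\pm$, and write $\varphi(c)/c=\sum_{r\mid c}\mu(r)/r$. Put $n=am$, $M=ab^2$ and $y=\sqrt m/(c\sqrt M)$. Then $y=\sqrt n/q$ and $n^{-1/2}=a^{-1/2}(yc\sqrt M)^{-1}$. Hence
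\begin{equation}\label{Bgeo}
\mathcal B^\pm=\sum_{(a,b,r)\in\mathcal T}\frac{\mu(b)\mu(r)}{\sqrt a\,br}\sum_mA(am)
\sum_{\substack{r\mid c\\(c,M)=1}}\frac{S(\pm m\overline M,1;c)}{c\sqrt M}\,\phi_{am}\Big(\frac{4\pi\sqrt m}{c\sqrt M}\Big).
\end{equation}
Here $\mathcal T$ is the set of triples with $abr$ squarefree and $abr\le Q\max(\operatorname{supp}W)$, and
\begin{equation}\label{phin}
\phi_n(4\pi y):=\frac{V(y^2)}y\,W\Big(\frac{\sqrt n}{Qy}\Big)
=\int_{(2)}2\widetilde W(2s)\,Q^{2s}n^{-s}\,\Phi_s(4\pi y)\,\frac{ds}{2\pi i}.
\end{equation}

\subsection{Step 3: Kuznetsov formula}
Each $\phi_n$ has compact support in $(0,\infty)$, so Lem.~\ref{kuz} applies to \eqref{Bgeo}. After inserting \eqref{phin}, everything converges absolutely by Lem.~\ref{bessel}(a). We have proved the following.

\begin{prop}\label{specid}
With $N=ab^2r$ and $D_{\pi,N}(s):=\sum_mA(am)\varrho_\pi(m)(am)^{-s}$, we have
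\begin{equation}\label{speceq}
\mathcal B^\pm=\sum_{(a,b,r)\in\mathcal T}\frac{\mu(b)\mu(r)}{\sqrt a\,br}\int_{N_\pi\mid N}\omega^\pm_{\pi,N}
\int_{(2)}2\widetilde W(2s)\,Q^{2s}D_{\pi,N}(s)\,\widehat\Phi_s^\pm(\pi)\,\frac{ds}{2\pi i}\,d\pi .
\end{equation}
\end{prop}

Both $\varrho_\pi$ and $D_{\pi,N}$ depend on the triple $(a,b,r)$ and not only on $N$.

\section{Step 4: The non-polar spectrum and proof of Theorem \ref{glfour}}\label{nonpolar}

\begin{lemma}\label{dirichlet}
We have $D_{\pi,N}(s)=L(s,\Pi\times\pi)\,U_{\pi,N}(s)$, where $U_{\pi,N}$ is holomorphic for $\sigma>1/2+\theta$ and satisfies there
\[
U_{\pi,N}(s)\ll N^\varepsilon\,\frac{\alpha^*(a)}{a^\sigma}\max_{d\mid N/N_\pi}\alpha^*(d)\,d^{1/2-\sigma}.
\]
The maximum is at most $(N/N_\pi)^{1/2}$, and it equals $1$ in cases \textup{(E)} and \textup{(M)}.
\end{lemma}

\begin{proof}
By \eqref{rho},
\[
D_{\pi,N}(s)=\sum_{d\mid N/N_\pi}c_\pi(d)\sqrt d\ \prod_p\mathcal S_{v_p(ad)},\qquad
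\mathcal S_j:=\sum_{i\ge j}A(p^i)\lambda_\pi(p^{i-j})X^i,\qquad X:=p^{-s}.
\]
Suppose $p\nmid N$, and write $\lambda_\pi(p)=\beta+\beta^{-1}$. Then
\begin{equation}\label{Szero}
\mathcal S_0=\frac{\beta\,\mathcal P_p(\beta X)^{-1}-\beta^{-1}\mathcal P_p(X/\beta)^{-1}}{\beta-\beta^{-1}}
=\frac{1-e_2(p)X^2+e_3(p)\lambda_\pi(p)X^3-\lambda_\pi(p^2)X^4}{\mathcal P_p(\beta X)\,\mathcal P_p(X/\beta)} .
\end{equation}
The last denominator is $L_p(s,\Pi\times\pi)^{-1}$. By \eqref{ejbound}, the product of the numerators converges absolutely for $\sigma>1/2+\theta$, uniformly in $\pi$.

Suppose $p\mid N$, so that $j=v_p(ad)\le2$. We have $|A(p^i)|\le(i+1)^3\alpha^*(p)^i$ and $|\lambda_\pi(p^i)|\le(i+1)p^{i\theta}$. Since $\alpha^*(p)p^{\theta-\sigma}\le 2^{1/2+\theta-\sigma}<1$, it follows that $\mathcal S_j\ll(\alpha^*(p)p^{-\sigma})^j$ and $L_p(s,\Pi\times\pi)^{-1}\ll1$. Multiplying these bounds proves the lemma.
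\end{proof}

Call $\pi$ \emph{polar} if $L(s,\Pi\times\pi)$ has a pole. In case (E), the polar $\pi$ are the Eisenstein series of conductor $1$. In case (M), they are $f_1$ and $f_2$. In case (C) there are none.

For each non-polar $\pi$, move the $s$-contour in \eqref{speceq} to $\re s=\sigma_1$. Since $|\im t_\pi|\le\theta<\sigma_1-1/2$, Lem.~\ref{bessel}(a) shows that $\widetilde W(2s)\widehat\Phi^\pm_s(\pi)$ decays rapidly in both $s$ and $t_\pi$. The cusp forms of conductor $\ell\mid N$ are handled by \eqref{meancusp}. For the Eisenstein series of conductor $\ell=h^2$ we have
\[
L(s,\Pi\times\pi)=L(s+it,\Pi\times\psi)\,L(s-it,\Pi\times\overline\psi).
\]
The sum of its absolute value over $\psi$ is $\ll\ell^{1+\varepsilon}(|s|+|t|)^B$, by \eqref{meanchar} if $h>1$ and by convexity if $h=1$. By Lem.~\ref{dirichlet} and \eqref{ejbound}, the non-polar spectrum therefore contributes
\begin{equation}\label{nonpolarbd}
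\ll Q^{2\sigma_1+\varepsilon}\sum_{(a,b,r)\in\mathcal T}\frac{\alpha^*(a)}{a^{1/2+\sigma_1}br}\cdot\frac1N\sum_{\ell\mid N}\Big(\frac N\ell\Big)^{1/2}\ell\ \ll\ Q^{2\sigma_1+\varepsilon}.
\end{equation}
In case (C) this is all of $\mathcal B^\pm$, and Thm.~\ref{glfour} follows from \eqref{MB}. \qed

\section{Local analysis of the polar spectrum}\label{local}

From now on we are in case (E) or (M), and $\pi$ is polar. In particular $N_\pi=1$. By Lem.~\ref{dirichlet},
\begin{equation}\label{tailbd}
\frac{U_{\pi,N}(s)}{\sqrt a\,br\,\nu(N)}\ll(abr)^{-2+\varepsilon}\qquad(\sigma\ge\sigma_1).
\end{equation}
Move the contour in \eqref{speceq} to $\re s=1+\varepsilon$, and extend the sum from $\mathcal T$ to all triples with $abr$ squarefree. By \eqref{tailbd}, this costs $O(Q^{1+\varepsilon})$. With \eqref{nonpolarbd}, we obtain
\begin{equation}\label{Bpolar}
\mathcal B^\pm=\int_{\pi\ \mathrm{polar}}\omega^\pm_{\pi,1}\int_{(2)}2\widetilde W(2s)\,Q^{2s}L(s,\Pi\times\pi)H_\pi(s)\,\widehat\Phi^\pm_s(\pi)\,\frac{ds}{2\pi i}\,d\pi+O(Q^{2\sigma_1+\varepsilon}),
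\end{equation}
where
\[
H_\pi(s):=\sum_{a,b,r}\mu^2(abr)\,\frac{\mu(b)\mu(r)}{\sqrt a\,br}\,\frac{U_{\pi,N}(s)}{\nu(N)}
\]
is holomorphic and bounded for $\sigma\ge\sigma_1$. This sum over levels has a closed form.

\begin{lemma}\label{euler}
For $\sigma>1$, we have $L(s,\Pi\times\pi)H_\pi(s)=\prod_p\mathcal L_p$, where
\begin{equation}\label{Lp}
\mathcal L_p=\mathcal S_0+\frac1\Delta\Big(p\,\mathcal S_2-\mathcal S_0-\frac1{p-1}\Big),\qquad\Delta=(p-\beta^2)(p-\beta^{-2}).
\end{equation}
If $\beta^2\ne1$, then
\begin{equation}\label{Lp2}
\mathcal L_p=\frac{\mathcal P_p(\beta X)^{-1}}{(1-\beta^{-2})(1-\beta^{-2}/p)}+\frac{\mathcal P_p(X/\beta)^{-1}}{(1-\beta^2)(1-\beta^2/p)}+\frac{p^2-p-1}{(p-1)\Delta}.
\end{equation}
\end{lemma}

\begin{proof}
The four cases of \eqref{localrho} occur with the weights $1$, $-1/p$, $p^{-1/2}$ and $-1/p$. In the third case the index of $A$ is shifted by $p$. Therefore
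\[
\mathcal L_p=\mathcal S_0+\frac1\Delta\Big(-\frac{(p+1)\mathcal S_0-p\lambda\mathcal S_1}p+\big((p+1)\mathcal S_2-\lambda\mathcal S_1\big)-\frac{p^2\mathcal S_2-p\lambda\mathcal S_1+\mathcal S_0}{p(p-1)}\Big).
\]
The first two terms in the bracket add up to $(p+1)(\mathcal S_2-\mathcal S_0/p)$. The Hecke relation gives $\mathcal S_0-\lambda\mathcal S_1+\mathcal S_2=1$, so the last fraction equals $\mathcal S_2-\mathcal S_0/p+1/(p-1)$. This proves \eqref{Lp}. To deduce \eqref{Lp2}, insert \eqref{Szero} and
\[
\mathcal S_2=1+\frac{\beta^{-1}\mathcal P_p(\beta X)^{-1}-\beta\,\mathcal P_p(X/\beta)^{-1}}{\beta-\beta^{-1}}.\qedhere
\]
\end{proof}

In case (E), write $H(s,z):=H_\pi(s)$ for $\pi=|\cdot|^z\boxplus|\cdot|^{-z}$, so that $\beta=p^z$.

\begin{lemma}\label{Hlemma}
The function $H(s,z)$ is even in $z$. It extends holomorphically to $\sigma>1/2$, $|\re z|<1/2$, and is bounded when the real parts stay in a compact subset of this range. Moreover
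\[
\frac{\zeta(\frac12)^3H(\frac34,\frac14)}{\zeta(\frac32)}=\mathfrak C<0 .
\]
\end{lemma}

\begin{proof}
The Euler factor of $H$ is $H_p=(1-\beta X)^4(1-X/\beta)^4\mathcal L_p$. In the stated range, $\mathcal S_0\ll1$, $\mathcal S_2\ll p^{-2\sigma}$ and $|\Delta|\gg p^2$. By \eqref{Lp} and \eqref{Szero},
\[
H_p=1+O\big(p^{-2\sigma}+p^{|\re z|-3\sigma}+p^{2|\re z|-4\sigma}+p^{-2}\big).
\]
All four exponents are less than $-1$, which gives the continuation.

Take $(s,z)=(\frac34,\frac14)$ and $x=p^{-1/2}$. Then $\beta^{-2}=\beta X=x$, $X/\beta=x^2$ and $\Delta=p^2(1-x)(1-x^3)$. By \eqref{Lp2},
\[
(1-x^3)H_p=(1-x)^3(1+x)^4-x(1-x)^2(1-x^3)+(x^2-x^4-x^6)(1-x)^3(1-x^2)^3 .
\]
This is the Euler factor in \eqref{const}. It is positive because $x^2\le1/2$. The product converges absolutely and $\zeta(\frac12)<0$, so $\mathfrak C<0$.
\end{proof}

\section{Collecting residues: proof of Theorems \ref{fourth} and \ref{modular}}\label{polar}

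\subsection{Step 5: Poles from cusp forms}
In case (M), move the contour in \eqref{Bpolar} to $\re s=\sigma_1$. The only pole crossed is that of $L(s,f_1\times\pi)L(s,f_2\times\pi)$ at $s=1$. It is double if $f_1=f_2$ and simple otherwise. Its residue is $Q^2$ times a polynomial in $\log Q$ of degree at most $1$ or $0$ respectively. Thm.~\ref{modular} follows on inserting this in \eqref{MB} and combining the two parities. \qed

\subsection{Step 6: Poles from Eisenstein series}
In case (E), the main term of \eqref{Bpolar} is
\[
\mathcal E^\pm:=\frac1{\pi i}\int_{(0)}\int_{(2)}F^\pm(s,z)\,\frac{ds}{2\pi i}\,dz,
\]
where
\[
F^\pm(s,z):=2\widetilde W(2s)\,Q^{2s}\,\frac{\zeta(s+z)^4\zeta(s-z)^4}{\zeta(1+2z)\zeta(1-2z)}\,H(s,z)\,\widehat\Phi_s^\pm(z).
\]
Deform the $z$-contour to the path $\mathcal C$ which follows the imaginary axis but passes to the right of $0$, along a semicircle of small radius $\delta<\sigma_1-1/2$. For each $z\in\mathcal C$, move the $s$-contour to $\re s=\sigma_1$. By Lem.~\ref{bessel}(a), the new double integral is $O(Q^{2\sigma_1})$. We cross the two distinct poles $s=1\mp z$. As $F^\pm$ is even in $z$,
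\[
\mathcal E^\pm=\frac1{\pi i}\Big(\int_{\mathcal C}+\int_{\mathcal C'}\Big)R^\pm(z)\,dz+O(Q^{2\sigma_1}),\qquad
R^\pm(z):=\Res_{s=1-z}F^\pm(s,z),
\]
where $\mathcal C'$ is the mirror image of $\mathcal C$, oriented upwards and passing to the left of $0$.

We continue $R^\pm$ to $0\le\re z\le1-\sigma_1$ by Lem.~\ref{bessel}(b) and Lem.~\ref{Hlemma}. The residue involves at most three $s$-derivatives of $\zeta(s-z)^4$. At $s=1-z$, each such derivative is $\zeta(1-2z)$ times a polynomial in $\zeta$ and its derivatives at $1-2z$. The denominator $\zeta(1-2z)$ therefore cancels, and its zeros cause no poles. Also $\zeta(1+2z)^{-1}\ll(1+|z|)^\varepsilon$ in this strip.

Thus $R^\pm$ has only two possible poles there. One is at $z=0$, of order at most $7-2=5$. The other is at $z=1/4$, of order at most $4$, and comes from the pole of $\widehat\Phi^\pm_s(z)$ at $s=1/2+z$. Away from these points, the decay of $\widetilde W$ gives $R^\pm(z)\ll Q^{2-2\re z}(\log Q)^3(1+|z|)^{-2}$. Since $1/4<1-\sigma_1$, moving both contours to $\re z=1-\sigma_1$ yields
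\begin{equation}\label{Efinal}
\mathcal B^\pm=-2\Res_{z=0}R^\pm(z)-4\Res_{z=1/4}R^\pm(z)+O(Q^{2\sigma_1+\varepsilon}).
\end{equation}
The first residue is $Q^2$ times a polynomial in $\log Q$ of degree at most $4$. The second is $Q^{3/2}$ times a polynomial of degree at most $3$.

\subsection{Step 7: The secondary term}
Put $\mathsf L:=\log Q$. To find the coefficient of $\mathsf L^3$, we may replace every factor of $F^\pm$ other than $Q^{2s}$ by its leading term at $(\frac34,\frac14)$. By \eqref{archres} and Lem.~\ref{Hlemma}, this replaces $F^\pm$ by
\[
\frac{\mathfrak C\,\widetilde W(3/2)}2\cdot\frac{Q^{2s}}{(s+z-1)^4\,(s-\frac12-z)} .
\]
With $v=\frac12-2z$, we have
\[
\Res_{s=1-z}\frac{Q^{2s}}{(s+z-1)^4(s-\frac12-z)}
=\frac{Q^{3/2+v}}6\sum_{j=0}^3\binom3j(2\mathsf L)^{3-j}\frac{(-1)^jj!}{v^{j+1}} .
\]
The residue of this at $z=1/4$ is $-\frac1{12}Q^{3/2}(2\mathsf L-\mathsf L)^3$. Hence
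\begin{equation}\label{second}
-4\Res_{z=1/4}R^\pm(z)=\frac{\mathfrak C}6\,\widetilde W(3/2)\,Q^{3/2}\mathsf L^3+O(Q^{3/2}\mathsf L^2).
\end{equation}

By \eqref{MB}, $\mathcal M_0=\re(\mathcal B^++\mathcal B^-)$ and $\mathcal M_1=\re(\mathcal B^--\mathcal B^+)$, each formed with the function $V$ of its own parity. For $\kappa=0$, the two terms \eqref{second} add up to give the coefficient $\frac13\mathfrak C\,\widetilde W(3/2)$. For $\kappa=1$, note that \eqref{archres} does not depend on the sign. So $\widehat\Phi_s^--\widehat\Phi_s^+$ is holomorphic near $(\frac34,\frac14)$, and the residues at $z=1/4$ cancel completely. Thm.~\ref{fourth} now follows from \eqref{Efinal}. \qed

\section{Proof of Corollaries \ref{omega} and \ref{signs}}

\begin{proof}[Proof of Cor.~\ref{omega}]
Let $\varphi^*(q)$ be the number of primitive characters modulo $q$. The main term $\mathfrak m(q)$ of \cite{Y1,Wu} is the value at zero of a holomorphic function of four shifts. That function is a finite sum of terms
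\[
g\cdot\varphi^*(q)\,q^{-\rho}\prod_{p\mid q}g_p .
\]
Here $g$ is meromorphic in the shifts and independent of $q$, $\rho$ is a linear form in the shifts, and $g_p=1+O(p^{-1+\varepsilon})$ is holomorphic for small shifts. The series $\sum_q\varphi^*(q)q^{-w}\prod_{p\mid q}g_p$ is $\zeta(w-1)$ times an Euler product which converges absolutely for $\re w>1+\varepsilon$. Apply Mellin inversion, and then Cauchy's formula on a small circle in a generic complex line of shifts. This gives
\[
\sum_qW(q/Q)\,\mathfrak m(q)=Q^2P(\log Q)+O(Q^{1+\varepsilon})
\]
for some polynomial $P$. By \cite{Wu}, $E(q)\ll q^{1-\delta}$ for some $\delta>0$, so $P=P_4$. Thm.~\ref{fourth} now shows that, for $W\ne0$,
\[
\sum_qW(q/Q)E(q)\sim\frac{\mathfrak C}3\sum_qW(q/Q)\,q^{1/2}(\log q)^3 .
\]
As $W\ge0$, the corollary follows.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{signs}]
Take $W$ supported in $[1/20,20]$ and equal to $1$ on $[1/16,16]$. Write $\sum_\chi$ for the sum over primitive characters of parity $\kappa$, weighted by $W(q/Q)$. By \cite[Thm.~2]{RY}, there is a set of moduli in $[Q/16,16Q]$ over which the sum of $L(\frac12,\Pi\times\chi)$, for either parity, has absolute value $\gg Q^2(\log Q)^{-2}$. Hence $\sum_\chi|Z(\chi)|\gg Q^{2-\varepsilon}$. By Thm.~\ref{glfour},
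\[
\sum_\chi\max(\pm Z(\chi),0)=\frac12\sum_\chi|Z(\chi)|\pm\frac12\mathcal M_\kappa(Q)\gg Q^{2-\varepsilon}.
\]
On the other hand, $\sum_\chi Z(\chi)^2\ll Q^{2+\varepsilon}$ by \eqref{meanchar}. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\appendix

\section{Mean values: proof of Lemma \ref{mean}}\label{app}

The case $\ell=1$ of \eqref{meancusp} follows from convexity and Weyl's law, so assume $\ell>1$. In case (C) put $\Xi:=\Pi$. In the other cases let $\Xi$ be one of the degree two factors $1\boxplus1$, $f_1$, $f_2$. There are $\ll(\ell T^2)^{1+\varepsilon}$ forms $\pi$ in \eqref{meancusp}. By Cauchy--Schwarz, it therefore suffices to prove
\begin{equation}\label{meansq}
\sum_\pi|L(s,\Xi\times\pi)|^2\ll\ell^{1+\varepsilon}(T+|s|)^B .
\end{equation}

Let $L(s)=\sum\lambda(n)n^{-s}$ be one of the $L$-functions in \eqref{meansq} or \eqref{meanchar}, with $T=1$ in the latter case. It is entire, and its conductor $Y^2$ is $\ell^{\deg\Xi}$ or $q^4$ respectively. By Cauchy's theorem,
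\[
L(s)=\int_{(3)}\big(L(s+u)Y^u+L(s-u)Y^{-u}\big)\,e^{u^2}\,\frac{du}{2\pi i\,u}.
\]
Apply the functional equation to $L(s-u)$ and expand both Dirichlet series. Moving the contour far to the right shows that the terms with $n>X$ contribute $O(1)$, for any $X\ge Y^{1+\varepsilon}(T+|s|)^B$. For the remaining terms, move to $\re u=\varepsilon$ in the first integral and to $\re u=2\sigma-1+\varepsilon$ in the second. No pole of the dual gamma factor is crossed. Indeed $\re(1-s+u)>\sigma$ throughout, while those poles have real part less than $1/2+\theta$ for $\Xi\times\pi$ and less than $1/2$ for $\Pi\times\chi$. By Stirling's formula,
\begin{equation}\label{afe}
L(s)\ll1+Y^\varepsilon(T+|s|)^B\int_\R\Big|\sum_{n\le X}\frac{\lambda(n)}{n^{s+\varepsilon+iv}}\Big|\,e^{-|v|}\,dv .
\end{equation}

For \eqref{meanchar}, take $X=D^{2+\varepsilon}(1+|s|)^B$. The claim then follows from the multiplicative large sieve \cite[Thm.~7.13]{IK} and the Rankin--Selberg bound $\sum_{n\le X}|A(n)|^2\ll X^{1+\varepsilon}$.

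For \eqref{meansq}, we use the spectral large sieve \cite[Thm.~2]{DI}, with the harmonic weights removed by \cite{Iw}:
\[
\sum_{N_\pi=\ell,\ |t_\pi|\le T}\Big|\sum_{n\le X}a_n\lambda_\pi(n)\Big|^2\ll(\ell TX)^\varepsilon(\ell T^2+X)\sum_{n\le X}|a_n|^2 .
\]
By Cauchy's identity for Schur functions,
\[
\lambda(n)=\sum_{\substack{n_1n_2^2=n\\(n_2,\ell)=1}}A_\Xi(n_1,n_2)\lambda_\pi(n_1),\qquad
\sum_{n_1n_2^2\le X}|A_\Xi(n_1,n_2)|^2\ll X^{1+\varepsilon},
\]
where $A_\Xi(p^i,p^j)$ is the Schur polynomial of the partition $(i+j,j)$ in the Satake parameters of $\Xi$. The last bound is again Rankin--Selberg theory.

If $\Xi$ has degree two, then $A_\Xi(n_1,n_2)$ is independent of $n_2$, the series $\sum n_2^{-2\sigma}$ converges, and $X=\ell^{1+\varepsilon}(T+|s|)^B$. So \eqref{meansq} follows at once from \eqref{afe} and the large sieve.

If $\Xi$ has degree four, then $X=\ell^{2+\varepsilon}(T+|s|)^B$ and $\sigma=3/4$. Restrict to dyadic ranges $n_i\asymp X_i$, apply Cauchy--Schwarz in $n_2$, and apply the large sieve in $n_1$. The sum over $\pi$ of the squared modulus of this piece of the Dirichlet polynomial is
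\[
\ll(\ell TX)^\varepsilon\,X_2^{3-4\sigma}\,(\ell T^2+X_1)\,X_1^{1-2\sigma}\ll(\ell TX)^\varepsilon\big(\ell T^2+X^{1/2}\big).
\]
This proves \eqref{meansq}. \qed

\end{document}
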